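\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ddb}{i\partial\overline{\partial}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ve}{\varepsilon}

\begin{document}
\title[On the compactification problem of Yau]{On a problem of Yau regarding the compactification of K\"ahler manifolds with positive Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every complex dimension $n\geq3$ we construct a complete K\"ahler manifold with positive Ricci curvature which is not biholomorphic to a Zariski open subset of a compact complex manifold. This answers a question of Yau in the negative. The examples are Stein, have bounded geometry, and have infinite second Betti number.
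\end{abstract}

\maketitle

\section{Introduction}

The following compactification problem is due to Yau \cite{Yau}; see also the introductions of \cite{Mok} and \cite{Liu}.

\begin{question}\label{question}
Let $M$ be a complete noncompact K\"ahler manifold with positive Ricci curvature. Must $M$ be biholomorphic to a Zariski open subset of a compact K\"ahler manifold?
\end{question}

Mok \cite{Mok} and Liu \cite{Liu} gave affirmative answers under maximal volume growth together with further conditions on the curvature. When the bisectional curvature is positive, a recent preprint \cite{OpenAI} shows that $M$ is biholomorphic to $\C^n$. In the other direction, Anderson, Kronheimer and LeBrun \cite{AKL} found Ricci-flat K\"ahler surfaces of infinite topological type, and Sha and Yang \cite{SY} found Riemannian manifolds of infinite topological type with positive Ricci curvature. As far as we know, the case that is both K\"ahler and of strictly positive Ricci curvature has remained open.

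We show here that the answer to Question \ref{question} is negative for every $n\geq3$. For a suitable surface $Y$ from \cite{AKL}, the Stein manifold $\C^{n-2}\times Y$ carries a complete K\"ahler metric of bounded geometry with positive Ricci curvature, although $b_2(Y)=\infty$ (see Theorem \ref{main}). The same metrics have $\int\Ric^n=\infty$ (see Proposition \ref{mass}). We do not settle the case $n=2$.

Our construction shares the theme of sparse bumps with Yang's work \cite{Yang} on another problem of Yau. For the $U(n)$ invariant metrics of Wu and Zheng \cite{WZ}, the sign of the curvature amounts to the convexity of one generating function. Yang observed that one can insert infinitely many sparse, summable bumps into the second derivative of this function while keeping control of the geometry at large scales. He also observed that expressions which are linear in the concentrated component remain under control. Both observations have loose analogues here. The K\"ahler potential of $Y$ is a convex function on $\R^3$ with a sparse sequence of bumps. Each bump creates topology, and together they cost only logarithmic factors in the estimates. We then prescribe on $\C\times Y$ the Ricci form
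\[
\ddb\log\big(|w|^2+e^{\eta P}\big),
\]
where $P$ is a strictly plurisubharmonic function of slow growth on $Y$ and $\eta>0$ is small. This form is positive, and it is concentrated in a layer around $\{w=0\}$. In suitable variables the Monge--Amp\`ere equation is linear in the second derivative across the layer, and we are able to solve it with a complete metric.

Two tools are borrowed. The description of circle invariant K\"ahler metrics by a moment map goes back to LeBrun \cite{LeB} and Pedersen and Poon \cite{PP}. The plan of improving an approximate solution until its error decays faster than quadratically, and then solving exactly, is that of Tian and Yau \cite{TY} and Hein \cite{Hein}. It was carried out on fibred spaces in \cite{CR}, \cite{Li} and \cite{Sz}.

\section{Results of Anderson--Kronheimer--LeBrun and of Cheng--Yau}

This section records the two known theorems on which the construction rests. On a K\"ahler manifold we write $\Delta=\tr_\omega\ddb$, which is half the Riemannian Laplacian, and $|\partial f|^2=\frac12|df|^2$. Thus $i\partial f\wedge\overline\partial f\leq|\partial f|^2\omega$ for real $f$. The action of $J$ on $1$-forms is normalized by $dJdf=2\ddb f$.

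The first theorem extends the construction of Gibbons and Hawking \cite{GH} to infinitely many centres.

\begin{theorem}[\textbf{Ricci-flat surfaces of infinite type} \cite{AKL}]\label{akl}
Let $\mathcal A\subset\R^3$ be an infinite set with $\sum_{p\in\mathcal A}(1+|p|)^{-1}<\infty$, and put
\[
W(x)=\frac12\sum_{p\in\mathcal A}\frac1{|x-p|}.
\]
There is a $4$-manifold $Y$ with a circle action and orbit map $\pi:Y\to\R^3$, free except for one fixed point over each $p\in\mathcal A$, and a connection form $\vartheta$ with $d\vartheta=*dW$, such that
\[
g_Y=W|dx|^2+W^{-1}\vartheta^2,\qquad \omega_Y=dx_1\wedge\vartheta+W\,dx_2\wedge dx_3
\]
extend to a smooth complete Ricci-flat K\"ahler structure on $Y$. Here $Jdx_1=W^{-1}\vartheta$ and $Jdx_2=dx_3$. Near the fixed point over $p$, the map $\pi-p$ is the Hopf map, so $|\pi-p|$ is smooth. The space $H_2(Y;\R)$ is infinite dimensional.
\end{theorem}

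We identify invariant functions on $Y$ with functions on $\R^3$. For such functions,
\begin{equation}\label{lapY}
\Delta_Yf=\frac{\Delta_{\R^3}f}{2W},\qquad |\partial f|^2=\frac{|\nabla_{\R^3}f|^2}{2W}.
\end{equation}

A complete metric has \emph{bounded geometry} if its injectivity radius is positive and its curvature tensor and all its covariant derivatives are bounded. The second theorem is due to Cheng and Yau \cite{CY}. Its last assertion consists of the standard second and higher order estimates; see \cite[Section 3]{TY} and \cite[Chapter 4]{Hein}.

\begin{theorem}[\textbf{The perturbed Monge--Amp\`ere equation}]\label{cy}
Let $(X^n,\omega_0)$ be a K\"ahler manifold of bounded geometry, and let $F$ be a function which is bounded together with all its covariant derivatives. For each $\lambda\in(0,1]$ there is a function $u_\lambda$, bounded together with all its covariant derivatives, such that $\omega_0+\ddb u_\lambda$ is uniformly equivalent to $\omega_0$ and
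\[
(\omega_0+\ddb u_\lambda)^n=e^{F+\lambda u_\lambda}\omega_0^n.
\]
If $\sup|u_\lambda|$ is bounded independently of $\lambda$, then so are the constants of equivalence and all the $C^k$ norms of $u_\lambda$.
\end{theorem}

We also use Omori's maximum principle \cite{Om}: if $u$ is bounded above on a complete manifold of bounded curvature, there are points $x_j$ with $u(x_j)\to\sup u$ and $\nabla^2u(x_j)\leq j^{-1}g$.

\section{Counterexamples to Question 1.1}

From now on $Y$ is the surface of Theorem \ref{akl} with centres $p_j^\pm=(0,\pm4^j,0)$, $j\geq1$. Put $\rho=|x|$, fix $o\in\pi^{-1}(0)$, and define
\begin{equation}\label{K}
K=\sum_{j\geq1}\big(|x-p_j^+|+|x-p_j^-|-2\cdot4^j\big).
\end{equation}
The $j$-th term is nonnegative and vanishes at the origin. When $4^j\geq2\rho$ it is $O(\rho^24^{-j})$ and its gradient is $O(\rho4^{-j})$. The series defines a smooth function on $Y$. For finitely many centres, such a formula for the K\"ahler potential is classical.

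\begin{proposition}[\textbf{Geometry of the surface $Y$}]\label{geomY}
There is a constant $C_1\geq1$ such that the following hold with $r=(K+C_1)^{1/2}$.

(1) $\ddb K=\omega_Y$ and $|\partial K|^2\leq\frac{11}{10}r^2$. In particular $r$ is $1$-Lipschitz.

(2) $c(1+\rho)\leq r^2\leq C(1+\rho)\log(2+\rho)$.

(3) Put $s=r/\log(2+r)$. Then $|\nabla^k\mathrm{Rm}|\leq C_ks^{-2-k}$, and the injectivity radius is at least $cs$. Moreover $|\nabla^kK|\leq C_kr^2s^{-k}$.

(4) The function $P=r^{1/4}$ satisfies $\ddb P\geq c\,r^{-7/4}\omega_Y$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{geomY}]
Let subscripts denote partial derivatives on $\R^3$. All centres lie in $\{x_1=0\}$, so $K_1=2x_1W$. Also $\Delta_{\R^3}K=4W$, whence $K_{22}+K_{33}=2W-2x_1W_1$. Therefore
\[
JdK=2x_1\vartheta+K_2\,dx_3-K_3\,dx_2,
\]
and $d\vartheta=*dW$ gives $dJdK=2\omega_Y$.

For large $\rho$, let $N$ be the number of $j$ with $4^j\leq\rho$. Splitting the sums at $j=N$, we find
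\[
K=2N\rho+O(\rho),\qquad |\nabla_{\R^3}K|\leq2N+O(1),\qquad W\geq\frac{N-O(1)}{\rho}.
\]
By (\ref{lapY}), $|\partial K|^2\leq(1+o(1))K$ as $\rho\to\infty$. Hence (1) and (2) hold once $C_1$ is large.

For (3) it suffices to consider points $x$ with $\rho$ large. The ball $B(x,\rho/10)$ contains at most one centre. After its pole is removed, $W$ is harmonic and comparable to $N/\rho$ on $B(x,\rho/20)$. Put $d=\rho/N$ and use $x+d\xi$ as coordinates. Then $d^{-1}g_Y$ is the Gibbons--Hawking metric with potential
\[
d\cdot W(x+d\xi)=\widetilde W(\xi)+\frac1{2|\xi-\widetilde p|},
\]
where the last term may be absent. The function $\widetilde W$ is harmonic and lies between two fixed positive constants on $\{|\xi|\leq5\}$. If $|\widetilde p|\geq3$, the last term is a bounded harmonic function on $\{|\xi|\leq2\}$. In all cases, therefore, the metrics over $\{|\xi|\leq1\}$ belong to a $C^\infty$ precompact family. Since $\sqrt d$ is comparable to $s$, the curvature and injectivity bounds follow. The bounds on $K$ are the interior estimates for $\Delta_YK=2$ on balls of radius $cs$.

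Finally, (1) gives
\[
\ddb P=\tfrac18r^{-7/4}\big(\omega_Y-\tfrac78r^{-2}\,i\partial K\wedge\overline\partial K\big)\geq\tfrac18r^{-7/4}\big(1-\tfrac{77}{80}\big)\omega_Y.\qedhere
\]
\end{proof}

All functions and tensors on $Y$ considered below are invariant under the circle action. The next lemma says that such functions oscillate little near the core of $Y$.

\begin{lemma}[\textbf{Oscillation of invariant functions}]\label{osc}
Suppose $|f|\leq A$ and $|\Delta_Yf|\leq A'$ on $\{r\leq\Lambda\}$. Then for every $\ve\in(0,1)$,
\[
|f-f(o)|\leq C_\ve\Lambda^\ve(A\Lambda^{-2}+A')\,r^2\qquad\text{on }\{r\leq\Lambda\}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{osc}]
We may assume that $\Lambda$ is large in terms of $\ve$. Put $\rho_0=\Lambda^{2-\ve}$. By Proposition \ref{geomY}(2), the ball $B=\{\rho\leq\rho_0\}$ lies in $\{r\leq\Lambda\}$, and the claim is trivial where $\rho\geq\rho_0/2$.

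On $B$ write $f=f_1+f_2$, where $f_1$ is the Newtonian potential of $2W\Delta_Yf\cdot1_B$. By (\ref{lapY}), $f_2$ is harmonic off the centres. It is bounded, so it is harmonic in $B$. On $B$ we have $W\leq\sum_p|x-p|^{-1}+C/\rho_0$, the sum being over the $O(\log\rho_0)$ centres with $|p|\leq2\rho_0$. Hence
\[
|f_1|\leq CA'\rho_0\log\rho_0,\qquad
|\nabla_{\R^3}f_1|\leq CA'\sum_p\Big(1+\log_+\frac{\rho_0}{|x-p|}\Big).
\]
It follows that $|\nabla_{\R^3}f_2|\leq C(A/\rho_0+A'\log\rho_0)$ on $\{\rho\leq\rho_0/2\}$. Integration along the segment from $0$ to $x$ gives
\[
|f(x)-f(0)|\leq C(1+\rho)\big(A/\rho_0+A'\log^2\rho_0\big),
\]
and $1+\rho\leq Cr^2$.
\end{proof}

Next we introduce the linear operators. Let $\mu$ be the coordinate on the first factor of $Z=[0,\infty)\times Y$, and set
\[
\varphi=1-e^{-\mu},\qquad R^2=r^2+\frac{\mu^2}4,\qquad
L=\partial_\mu(\varphi\,\partial_\mu)+\Delta_Y,\qquad L_\infty=\partial_\mu^2+\Delta_Y.
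\]
The symbols $\nabla$, $\partial_Y$ and $\ddb_Y$ denote differentiation along $Y$ at fixed $\mu$.

We have $L(R^2)\geq2$, $L_\infty(R^2)\geq2$ and $|\partial K|^2+\mu^2/4\leq\frac{11}{10}R^2$. Consequently, for $0<b\leq\frac34$ and $\Lambda\geq0$,
\begin{equation}\label{barrier}
L\,(R^2+\Lambda^2)^{-b}\leq-\frac b{20}(R^2+\Lambda^2)^{-b-1}.
\end{equation}
The same inequality holds for $L_\infty$ on all of $\R\times Y$.

We also need a classical estimate for the derivative in $\mu$. If $|u|\leq A$ and $|L_\infty u|\leq A'$ on $\{|\mu-\mu_0|\leq\Lambda,\ d(\cdot,y_0)\leq\Lambda\}$, then
\begin{equation}\label{vertical}
|u_\mu(\mu_0,y_0)|\leq 3A/\Lambda+A'\Lambda.
\end{equation}
Indeed, $\Delta_Yd(\cdot,y_0)^2\leq4$ in the barrier sense, because $Y$ is Ricci-flat. So for $0\leq\sigma\leq\Lambda$ the maximum principle gives
\[
\tfrac12|u(\mu_0+\sigma,y)-u(\mu_0-\sigma,y)|\leq A\Lambda^{-2}\big(d(y,y_0)^2+\sigma^2\big)+(3A\Lambda^{-2}+A')\,\sigma(\Lambda-\sigma).
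\]
Now put $y=y_0$ and let $\sigma\to0$.

We define four classes of smooth functions, or tensors along $Y$, on $Z$. The bounds are required for all $j,k\geq0$ and all $\ve\in(0,1)$, with $C=C(j,k,\ve)$ and $m=m(j,k)$:
\begin{align*}
u\in S^a:&\quad|\partial_\mu^j\nabla^ku|\leq CR^{a-j+\ve}r^{-k};\\
u\in G^a:&\quad u\in S^a,\ \text{ and }\ |\partial_\mu^j\nabla^ku|\leq CR^{a-2-j+\ve}r^{2-k}\ \text{ for }k\geq1;\\
u\in B^a:&\quad|\partial_\mu^j\nabla^ku|\leq Cr^{a-k+\ve}e^{-\mu/2};\\
u\in T^a:&\quad|\partial_\mu^j\nabla^ku|\leq Cr^{a-k+\ve}(1+\mu)^m.
\end{align*}
The class $B^a$ describes the layer near $\mu=0$. The loss $\ve$ absorbs the logarithms in Proposition \ref{geomY}(3). Since $1\leq r\leq R\leq r(1+\mu)$, we have
\begin{equation}\label{rules}
\begin{gathered}
S^a+B^a\subset T^a,\qquad e^{-3\mu/4}T^a\subset B^a,\qquad T^aT^b\subset T^{a+b},\\
S^aS^b\subset S^{a+b},\qquad (S^a+B^a)B^b\subset B^{a+b}\ \text{ if }a<0.
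\end{gathered}
\end{equation}
Note also that $u\in G^a$ implies $\ddb_Yu\in S^{a-2}$.

\begin{proposition}[\textbf{The Neumann problem on $Z$}]\label{neumann}
Let $-1\leq a<2$ and $f\in S^{a-2}$. Let $h$ be a function on $Y$ with $|\nabla^kh|\leq C_{k,\ve}r^{a-1-k+\ve}$ for all $k$ and $\ve$. Then there is $u\in G^a$ with
\[
L_\infty u=f,\qquad u_\mu(0,\cdot)=h.
\]
The constants for $u$ depend only on those for $f$ and $h$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{neumann}]
Let $\chi$ be a cutoff function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Then $\mu h\chi(\mu/r)\in G^a$. Subtracting this function, we may assume $h=0$. Extend $f$ evenly to a locally Lipschitz function on $\R\times Y$. We first find an even solution with $|u|\leq C_\ve R^{a+\ve}$ for every $\ve$.

(\textbf{Case I}) $a<0$. Solve $L_\infty u=f$ with zero boundary values on an exhaustion by sublevel sets of $R$. For small $\ve$, the barrier (\ref{barrier}) with $b=-(a+\ve)/2$ bounds these solutions by $C_\ve R^{a+\ve}$. A subsequence converges to the required solution.

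(\textbf{Case II}) $a\geq0$. By a partition of unity in $R$, write $f=\sum_{l\geq0}f_l$ with $f_l$ supported in $\{2^{l-1}\leq R\leq2^{l+1}\}$. Using the barrier $(R^2+4^l)^{-1/2}$ in the same way, we obtain even solutions of $L_\infty u_l=f_l$ with $|u_l|\leq C2^{l(a+\ve)}$.

On $\{R<2^{l-1}\}$ we have $L_\infty u_l=0$. Two applications of (\ref{vertical}) give
\[
|\Delta_Yu_l|=|\partial_\mu^2u_l|\leq C2^{l(a-2+\ve)}\qquad\text{on }\{R\leq2^{l-3}\}.
\]
Apply Lemma \ref{osc} to $u_l(0,\cdot)$, and use that $u_l$ is even in $\mu$. This yields
\[
|u_l-u_l(0,o)|\leq C2^{l(a-2+2\ve)}R^2\qquad\text{on }\{R\leq2^{l-3}\}.
\]
As $a<2$, the series $u=\sum_l(u_l-u_l(0,o))$ converges locally uniformly, and $|u|\leq CR^{a+2\ve}$ for all small $\ve$.

In both cases $u_\mu(0,\cdot)=0$, and $u$ is smooth on $Z$ by regularity for the Neumann problem. It remains to estimate the derivatives.

On $\{\mu\leq4r\}$ the functions $R$ and $r$ are comparable. There the interior and boundary Schauder estimates on balls of radius $cs$ give all the bounds defining $G^a$.

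At a point with $\mu\geq4r$, apply (\ref{vertical}) to $\partial_\mu^{j-1}u$ with $\Lambda=\mu/4$. By induction on $j$, we get $|\partial_\mu^ju|\leq CR^{a-j+\ve}$ on all of $Z$. Therefore
\begin{equation}\label{slice}
\Delta_Y\partial_\mu^ju=\partial_\mu^jf-\partial_\mu^{j+2}u=O(R^{a-2-j+\ve}).
\end{equation}
Lemma \ref{osc}, applied on each slice with $\Lambda=\mu$, now gives
\begin{equation}\label{sliceosc}
|\partial_\mu^ju(\mu,y)-\partial_\mu^ju(\mu,o)|\leq CR^{a-2-j+\ve}r^2\qquad\text{if }r(y)\leq\mu.
\end{equation}
Suppose that the bounds defining $G^a$ hold for all $j$ and for up to $k$ derivatives along $Y$. Then for $l\leq k$, the $l$-th derivative along $Y$ of the right side of (\ref{slice}) is $O(R^{a-2-j+\ve}r^{-l})$. Combine this with (\ref{sliceosc}) and the $W^{k+2,p}$ estimate, $p>4$, on balls of radius $cs$ in $Y$. We obtain
\[
|\nabla^{k+1}\partial_\mu^ju|\leq CR^{a-2-j+\ve}r^{1-k}\qquad\text{where }\mu\geq4r.
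\]
This completes the induction on $k$.
\end{proof}

To pass from $L_\infty$ to $L$, we put
\[
\mathcal E^a=S^{a-2}+B^{a-1},\qquad\mathcal P^a=G^a+B^{a-1}.
\]

\begin{proposition}[\textbf{An approximate inverse for $L$}]\label{inverse}
Let $-1\leq a<2$ and $E\in\mathcal E^a$. Then there is $u\in\mathcal P^a$ with $Lu-E\in B^{a-3}$. All constants depend only on those for $E$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{inverse}]
Write $E=f+g$ with $f\in S^{a-2}$ and $g\in B^{a-1}$. Let $u_1\in G^a$ be given by Proposition \ref{neumann} with $h=\int_0^\infty g\,d\mu$. The function
\[
g_1=g+\partial_\mu(e^{-\mu}\partial_\mu u_1)
\]
lies in $B^{a-1}$, and $\int_0^\infty g_1\,d\mu=0$. Thus
\[
\varphi^{-1}\int_0^\mu g_1\,d\mu'=-\varphi^{-1}\int_\mu^\infty g_1\,d\mu'
\]
is smooth at $\mu=0$ and belongs to $B^{a-1}$. Let $u_2\in B^{a-1}$ be its primitive in $\mu$ which vanishes at infinity. Since $L=L_\infty-\partial_\mu(e^{-\mu}\partial_\mu)$, we have $L(u_1+u_2)=E+\Delta_Yu_2$.
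\end{proof}

We now turn to K\"ahler metrics on $X=\C\times Y$. Let $w$ be the coordinate on $\C$ and $\theta=\arg w$. For $\eta>0$ consider the volume form
\begin{equation}\label{target}
\Omega_\eta=\frac{3\,i\,dw\wedge d\overline w\wedge\omega_Y^2}{|w|^2+e^{\eta P}}.
\end{equation}
For a smooth function $v$ on $Z$, put
\[
H=\ddb_Yv,\qquad\omega_\mu=\omega_Y-H,\qquad D=\frac{\omega_\mu^2}{\omega_Y^2}=1-\Delta_Yv+\det H,\qquad q=\eta P-v_\mu.
\]

\begin{proposition}[\textbf{Metrics on $X$ in terms of the function $v$}]\label{ansatz}
Suppose $\omega_\mu>0$ and $1+\varphi v_{\mu\mu}\geq\frac12$. Then the relation $|w|^2=(e^\mu-1)e^{v_\mu}$ defines $\mu$ as a smooth function on $X$, and $X$ carries a K\"ahler form $\omega_0$ with metric
\begin{equation}\label{metric}
g_0=\frac{1+\varphi v_{\mu\mu}}{2\varphi}\,d\mu^2+\frac{2\varphi}{1+\varphi v_{\mu\mu}}\big(d\theta-\operatorname{Im}\partial_Yv_\mu\big)^2+g_\mu .
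\end{equation}
Here $g_\mu$ is the metric of $\omega_\mu$. Moreover,
\begin{equation}\label{ratio}
\frac{\Omega_\eta}{\omega_0^3}=\frac{1+\varphi v_{\mu\mu}}{D\,\big(1+e^{-\mu}(e^q-1)\big)}.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{ansatz}]
Put $t=\log|w|^2=\log(e^\mu-1)+v_\mu$ and $U=\partial_\mu t=\varphi^{-1}+v_{\mu\mu}$. Then $U\geq\frac12$, and $\partial_\mu e^t=e^{\mu+v_\mu}(1+\varphi v_{\mu\mu})>0$. So $\mu\mapsto e^t$ is a diffeomorphism of $[0,\infty)$ for each point of $Y$. Hence $\mu$ and
\[
\Phi=K+\int_0^\mu\frac{\sigma\,d\sigma}{\varphi(\sigma)}+\mu v_\mu-v
\]
are smooth on $X$. We have $d\Phi=\mu\,dt+d_Y(K-v)$ and $\partial\mu=U^{-1}\alpha$, where
\[
\alpha=\frac{dw}w-\partial_Yv_\mu=\frac U2\,d\mu+i\big(d\theta-\operatorname{Im}\partial_Yv_\mu\big).
\]
Differentiating once more gives
\[
\omega_0:=\ddb\Phi=U^{-1}\,i\alpha\wedge\overline\alpha+\omega_\mu ,
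\]
which is (\ref{metric}). The form is positive along $w=0$ as well, since $U|w|^2\to e^{v_\mu}$ there. Finally,
\[
\omega_0^3=\frac{3D}{U|w|^2}\,i\,dw\wedge d\overline w\wedge\omega_Y^2,\qquad
\frac{|w|^2}{|w|^2+e^{\eta P}}=\frac{\varphi}{1+e^{-\mu}(e^q-1)},
\]
and (\ref{ratio}) follows.
\end{proof}

For $v=0$, formula (\ref{metric}) gives the product $g_*$ of Hamilton's cigar $i\,dw\wedge d\overline w/(1+|w|^2)$ with $Y$. By Proposition \ref{geomY}(3), $g_*$ has bounded geometry.

The equation $\omega_0^3=\Omega_\eta$ is equivalent to the vanishing of
\[
\mathcal N(v)=1+\varphi v_{\mu\mu}-D\big(1+e^{-\mu}(e^q-1)\big).
\]
Expanding, we find
\begin{equation}\label{N}
\begin{gathered}
\mathcal N(v)=Lv-\eta e^{-\mu}P-\mathcal Q(v),\\
\mathcal Q(v)=\det H+e^{-\mu}(e^q-1-q)+(D-1)e^{-\mu}(e^q-1).
\end{gathered}
\end{equation}
The derivative $v_{\mu\mu}$ does not occur in $\mathcal Q$. In what follows, a statement such as $u\in\eta S^a$ means that $u/\eta\in S^a$ with constants independent of the small parameter $\eta$.

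\begin{proposition}[\textbf{An approximate solution}]\label{approx}
There is $v_1\in G^{5/4}$ and, for all small $\eta>0$, a function $v\in\eta v_1+\eta\mathcal P^{1/2}$ such that $\mathcal N(v)\in\eta\mathcal E^{-3/2}$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{approx}]
By Proposition \ref{neumann}, choose $v_1\in G^{5/4}$ with $L_\infty v_1=0$ and $\partial_\mu v_1(0,\cdot)=P$. Since $\partial_\mu^2v_1\in S^{-3/4}$, the function
\[
P-\partial_\mu v_1=-\int_0^\mu\partial_\mu^2v_1\,d\mu'
\]
belongs to $T^{-3/4}$ and is bounded by $C\mu$. Therefore every $v\in\eta v_1+\eta\mathcal P^{1/2}$ satisfies
\begin{equation}\label{sizes}
H\in\eta(S^{-3/4}+B^{-5/2}),\qquad q\in\eta T^{-1/2},\qquad|q|\leq C\eta(1+\mu).
\end{equation}
For small $\eta$ we have $|q|\leq1+\mu/4$. Hence
\begin{equation}\label{expo}
e^{-\mu+\sigma q}\,T^b\subset B^b\qquad\text{uniformly for }0\leq\sigma\leq1.
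\end{equation}

First take $v=\eta v_1$. We have
\[
Lv_1-e^{-\mu}P=-e^{-\mu}\big(P-\partial_\mu v_1+\partial_\mu^2v_1\big)\in B^{-3/4}.
\]
Also $\det H\in\eta S^{-3/2}$, and by (\ref{sizes}) and (\ref{expo}) the other two terms of $\mathcal Q(v)$ lie in $\eta B^{-1}$. Thus $\mathcal N(\eta v_1)\in\eta\mathcal E^{1/2}$.

Next suppose $v\in\eta v_1+\eta\mathcal P^{1/2}$ and $\mathcal N(v)\in\eta\mathcal E^a$, where $-1\leq a\leq\frac12$. Proposition \ref{inverse} provides $u\in\eta\mathcal P^a$ with $Lu+\mathcal N(v)\in\eta B^{a-3}$. We claim that
\begin{equation}\label{gain}
\mathcal Q(v+u)-\mathcal Q(v)\in\eta\big(S^{a-5/2}+B^{a-3/2}\big)=\eta\,\mathcal E^{a-1/2}.
\end{equation}
To see this, differentiate $\mathcal Q$ along the segment from $v$ to $v+u$, on which (\ref{sizes}) and (\ref{expo}) hold uniformly. Denoting this derivative by a dot, we have
\[
\dot H\in\eta(S^{a-2}+B^{a-3}),\qquad\dot D\in\eta T^{a-2},\qquad\dot q=-u_\mu\in\eta T^{a-1}.
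\]
By (\ref{rules}) and (\ref{expo}), the derivatives of the three terms of $\mathcal Q$ satisfy
\begin{gather*}
(\det H)^{\textstyle\cdot}\in\eta\big(S^{a-11/4}+B^{a-15/4}\big),\qquad e^{-\mu}(e^q-1)\dot q\in\eta B^{a-3/2},\\
\dot D\,e^{-\mu}(e^q-1)+(D-1)e^{-\mu+q}\dot q\in\eta B^{a-7/4}.
\end{gather*}
This proves (\ref{gain}). By (\ref{N}), $\mathcal N(v+u)\in\eta\mathcal E^{a-1/2}$. Performing this step for $a=\frac12,0,-\frac12,-1$ in turn proves the proposition.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
For every $n\geq3$, the Stein manifold $M=\C^{n-2}\times Y$ admits a complete K\"ahler metric of bounded geometry whose Ricci curvature is positive everywhere. Its second Betti number is infinite. In particular $M$ is not biholomorphic, or even homotopy equivalent, to a Zariski open subset of a compact complex manifold.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
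We begin with $n=3$. Let $v$ be given by Proposition \ref{approx}, with $\eta$ small.

(\textbf{Step 1}) \emph{The background metric.} From $v\in\eta(G^{5/4}+B^{-1/2})$ we get
\begin{equation}\label{small}
v_{\mu\mu},\ \nabla v_\mu,\ H\ \in\ \eta\big(S^{-3/4}+B^{-1/2}\big).
\end{equation}
These quantities are $O(\eta)$ together with all their derivatives, so Proposition \ref{ansatz} applies.

Use $(\mu,\theta,y)$ to identify $X$ smoothly with the product of the cigar and $Y$. The $1$-forms $d\mu$ and $\varphi\,d\theta$ are smooth on the cigar, and all their covariant derivatives are bounded. With $\kappa=(1+\varphi v_{\mu\mu})^{-1}$ and $\gamma=\operatorname{Im}\partial_Yv_\mu$, formula (\ref{metric}) reads
\[
g_0-g_*=\tfrac12v_{\mu\mu}\,d\mu^2-2\kappa v_{\mu\mu}(\varphi\,d\theta)^2-4\kappa\,(\varphi\,d\theta)\,\gamma+2\kappa\varphi\,\gamma^2+(g_\mu-g_Y).
\]
Hence $\|g_0-g_*\|_{C^k(g_*)}\leq C_k\eta$ for every $k$. In particular $g_0$ is complete and has bounded geometry.

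Write $\Omega_\eta=e^F\omega_0^3$. By (\ref{ratio}),
\[
e^F=1+\frac{\mathcal N(v)}{D\big(1+e^{-\mu}(e^q-1)\big)}.
\]
By (\ref{sizes}) and (\ref{expo}), the denominator is $1+O(\eta)$ and has bounded derivatives. Since $\mathcal N(v)\in\eta(S^{-7/2}+B^{-5/2})$, all derivatives of $F$ are bounded, and
\begin{equation}\label{Fdecay}
|F|\leq C\eta R^{-9/4}.
\end{equation}

(\textbf{Step 2}) \emph{A barrier.} Let $h=R^{-1/4}$. By (\ref{metric}), the Laplacian of $\omega_0$ on functions of $(\mu,y)$ is
\[
\Delta_0h=D^{-1}\partial_\mu\big(D\kappa\varphi\,h_\mu\big)+\tr_{\omega_\mu}\ddb_Yh.
\]
Proposition \ref{geomY}(1) gives
\[
|h_{\mu\mu}|+|\ddb_Yh|\leq CR^{-9/4},\qquad|h_\mu|\leq C\mu R^{-9/4},
\]
while (\ref{small}) gives $|\kappa-1|+|H|+\mu|\kappa_\mu|+\mu|D_\mu|\leq C\eta$. Thus $|\Delta_0h-Lh|\leq C\eta R^{-9/4}$. By (\ref{barrier}) with $b=\frac18$, for small $\eta$ we obtain
\[
\Delta_0h\leq-\tfrac1{200}R^{-9/4}.
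\]
The gradient and the Hessian of $R^2$ with respect to $g_0$ are $O(R)$. So the full complex Hessian of $h$ on $X$ satisfies $|\ddb h|\leq CR^{-5/4}$, and $|\ddb h|^2\leq CR^{-9/4}$.

For small $\eta$, the forms $\omega_\pm=\omega_0\pm\sqrt\eta\,\ddb h$ are therefore uniformly equivalent to $\omega_0$, and
\[
\log\frac{\omega_\pm^3}{\omega_0^3}=\pm\sqrt\eta\,\Delta_0h+O(\eta R^{-9/4}).
\]
In view of (\ref{Fdecay}), we can fix $\eta$ so small that
\begin{equation}\label{subsuper}
\omega_+^3\leq e^F\omega_0^3\leq\omega_-^3.
\end{equation}

(\textbf{Step 3}) \emph{The exact solution.} Let $u_\lambda$ be given by Theorem \ref{cy}. We claim that $|u_\lambda|\leq\sqrt\eta\,h$.

Suppose $\delta=\sup(u_\lambda-\sqrt\eta\,h)>0$. Along a sequence of points given by Omori's principle, we have $u_\lambda\geq\delta-o(1)$ and
\[
0<\omega_0+\ddb u_\lambda\leq\omega_++o(1)\omega_0.
\]
By (\ref{subsuper}), $e^{F+\lambda u_\lambda}\leq e^F+o(1)$ along this sequence. This is impossible, since $F$ is bounded and $\lambda\delta>0$. The lower bound follows in the same way, using $\omega_-$.

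Thus $\sup|u_\lambda|$ is bounded independently of $\lambda$. By Theorem \ref{cy}, a subsequence converges smoothly on compact sets as $\lambda\to0$. The limit $u$ has bounded derivatives of all orders, the form $\omega=\omega_0+\ddb u$ is uniformly equivalent to $\omega_0$, and $\omega^3=\Omega_\eta$. In particular $\omega$ is complete and has bounded geometry.

(\textbf{Step 4}) \emph{The Ricci form.} Put $\zeta=|w|^2e^{-\eta P}$ and $\beta=dw-\eta w\,\partial P$. Since $\omega_Y$ is Ricci-flat, (\ref{target}) gives
\begin{equation}\label{ricci}
\Ric(\omega)=\ddb\log\big(|w|^2+e^{\eta P}\big)=\frac{\eta}{1+\zeta}\,\ddb P+\frac{e^{-\eta P}}{(1+\zeta)^2}\,i\beta\wedge\overline\beta.
\end{equation}
By Proposition \ref{geomY}(4), the first term is positive on every $(1,0)$-vector with a nonzero component along $Y$. The second term is nonnegative, and it is positive on $\partial_w$. Hence $\Ric(\omega)>0$ everywhere.

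For $n>3$, take the product of $(X,\omega)$ with $n-3$ cigars. The function $K+\sum|w_i|^2$ is a strictly plurisubharmonic exhaustion of $M$, so $M$ is Stein by Grauert's theorem. By Theorem \ref{akl}, $b_2(M)=b_2(Y)=\infty$. On the other hand, a compact complex manifold has a finite triangulation in which a given closed analytic subset is a subcomplex \cite{Lo}. A Zariski open subset therefore has finite Betti numbers.
\end{proof}

Yang \cite[Question 1.2]{Yang} asked whether the scale invariant integrals of $\Ric^k\wedge\omega^{n-k}$ over large balls stay bounded. He proved that they do for $U(n)$ invariant metrics with nonnegative bisectional curvature. Our examples show that for $k=n$, positive Ricci curvature is not enough.

\begin{proposition}\label{mass}
The metrics of Theorem \ref{main} satisfy $\int_M\Ric^n=\infty$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{mass}]
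The cigar has positive total curvature, so it suffices to treat $n=3$. Integrate the cube of (\ref{ricci}) over the fibres $\C$, and then use Proposition \ref{geomY}(4):
\[
\int_X\Ric^3=2\pi\eta^2\int_Y(\ddb P)^2\geq c\int_{\R^3}r^{-7/2}\,W\,dx.
\]
Since $W\geq c/(1+\rho)$, Proposition \ref{geomY}(2) bounds the last integral from below by $c\int_2^\infty\rho\,(\rho\log\rho)^{-7/4}\,d\rho=\infty$.
\end{proof}

\begin{remark}
The metric $\omega$ is uniformly equivalent to $g_*$, so balls of radius $\Lambda$ in $X$ have volume $O(\Lambda^5)$. The volume growth is thus not maximal, in agreement with \cite{Mok} and \cite{Liu}. Our construction says nothing about Question \ref{question} in complex dimension two, or under the additional assumption of maximal volume growth.
\end{remark}

\end{document}
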